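\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\iso}{\overset{\sim}{\longrightarrow}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{para}[lemma]{}
\numberwithin{equation}{section}

\begin{document}
\title{Spinor groups and powers of the fundamental ideal}
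\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every power $I^n$, $n\ge 3$, of the fundamental ideal contains quadratic forms whose spinor group is not retract rational. The least dimension of such a form is $3\cdot 2^{n-1}$. Spinor groups with trivial Tits algebras can fail to be retract rational exactly in the dimensions $\ge 11$. These results come from an invariant of $R$-equivalence with values in a quotient of a binary code, which is an isomorphism over iterated Laurent series fields with algebraically closed residue field.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\begin{para}
Let $q$ be a nondegenerate quadratic form of dimension $\ge 3$ over a field $F$ of characteristic $\ne 2$. This article answers the following question in the negative:
\begin{quote}
is the variety $\Spin(q)$ rational when the Witt class of $q$ lies in a sufficiently high power $I^nF$ of the fundamental ideal?
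\end{quote}
The first case is $n=3$. We call $q$ \emph{strongly inner} if its even Clifford algebra is a matrix algebra over $F$ or a product of two such algebras. Equivalently, $\Spin(q)$ is of inner type and has trivial Tits algebras. In even dimension this means $q\in I^3F$. In odd dimension it means $q\perp\langle c\rangle\in I^3F$ for some $c\in F^*$.
\end{para}

\begin{para}
The first non-rational spinor groups were found by Platonov \cite{platonov}, by means of the reduced Whitehead group of the Clifford algebra. Merkurjev's theorem \cite{me1} shows that the spinor group of every anisotropic Albert form is non-rational. Chernousov and Merkurjev \cite{cm} expressed $\Spin(q)(F)/R$ through the $K$-cohomology of the quadric of $q$, and gave non-rational examples in every dimension $\ge 6$. To our knowledge, none of the published examples is strongly inner.

For adjoint groups the situation is better understood. After the examples of Merkurjev \cite{me2} and Gille \cite{gille}, Bhaskhar \cite{bhaskhar} constructed forms in every $I^n$ whose adjoint group is not stably rational. Here is the simply connected case, with the optimal dimensions.
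\end{para}

\begin{theorem}\label{tIn}
Let $n\ge 3$.\\
a) Let $k$ be a field of characteristic $\ne 2$. Let $d=2^{n+1}-2^i$ with $1\le i\le n-1$, or let $d$ be a sufficiently large even integer. Then there are a field $F=k(t_1,\dots,t_r)$ and a form $q\in I^nF$ of dimension $d$ such that $\Spin(q)$ is not retract rational. If $-1$ is a square in $k$, then moreover $\Spin(q)(F)/R\ne 1$. For $d=3\cdot 2^{n-1}$ one may take $r=n+2$.\\
b) Over any field $F$ of characteristic $\ne 2$, if $q\in I^nF$ and $\dim q<3\cdot 2^{n-1}$, then $\Spin(q)$ is stably rational.
\end{theorem}

By Karpenko's theorem \cite{karpenko}, part a) covers all the dimensions strictly between $2^n$ and $2^{n+1}$ which an anisotropic form in $I^n$ can have. For strongly inner forms we obtain the complete list of dimensions.

\begin{theorem}\label{tinner}
Let $d\ge 3$. If $d\le 10$, the spinor group of every strongly inner form of dimension $d$ is stably rational. If $d\ge 11$, then for every field $k$ of characteristic $\ne 2$ there is a strongly inner form of dimension $d$ over some $k(t_1,\dots,t_r)$ whose spinor group is not retract rational.
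\end{theorem}

We do not obtain a rationality criterion for an arbitrary form.

\begin{para}\label{sdef}
Both theorems rest on a computation of $R$-equivalence. Let $S$ be a finite subset of an $\F_2$-vector space. The subsets of $S$ form an $\F_2$-vector space under symmetric difference. A \emph{word} is a subset of $S$ which has even cardinality and whose elements add up to $0$. Let $C(S)$ be the space of words, let $C_4(S)$ be the subspace spanned by the words of cardinality $4$, and put
\[\Phi(S)=C(S)/C_4(S).\]

Let $v$ be a valuation on $F$, with value group $\Gamma$ of any rank. A form is \emph{monomial with support} $S\subset\Gamma/2\Gamma$ if it is given as
\begin{equation}\label{eqmon}
q=\langle a_s\rangle_{s\in S},\qquad v(a_s)\equiv s \pmod{2\Gamma}.
\end{equation}
For $J\subset S$ we write $a_J=\prod_{s\in J}a_s$.
\end{para}

\begin{theorem}\label{tmain}
Let $q$ be monomial with support $S$, where $|S|\ge 3$.\\
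a) There is a homomorphism
\begin{equation}\label{eqdelta}
\delta:\Spin(q)(F)/R\to \Phi(S).
\end{equation}
Its image contains the class of every word $J$ such that $a_J\in F^{*2}$.\\
b) Suppose that $(F,v)$ is henselian, with quadratically closed residue field of characteristic $\ne 2$. Then every anisotropic form over $F$ is isometric to a monomial form, and \eqref{eqdelta} is bijective.
\end{theorem}

\begin{para}
One may ask whether $R$-equivalence on $\Spin(q)(F)$ always comes from small subforms, such as Albert forms. It does not.
\end{para}

\begin{corollary}\label{cbch}
Let $k$ be algebraically closed of characteristic $\ne 2$. Let $n,e\ge 2$ and $m>2e(n-1)$, and put $F=k((t_1))\dots((t_{em}))$. There is a form $q\in I^nF$ of dimension $2^m$ with the following properties.\\
a) The group $\Spin(q)(F)/R$ is an $\F_2$-vector space of dimension at least $2^m-em-1>0$.\\
b) For every subform $q'\subset q$ of dimension $\le 2e+1$, the map $\Spin(q')(F)\to\Spin(q)(F)/R$ is trivial.
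\end{corollary}

By \cite{cm}, $\Spin(q)(F)/R$ is the kernel of the norm map $A_0(X_q,K_1)\to F^*$, where $X_q$ is the projective quadric of $q$. So these results also describe that kernel. Rost \cite{rost} proved that it vanishes for Pfister neighbours.

\begin{para}
Let us indicate how the proof goes. For a strongly inner form, the reduced Whitehead group of the Clifford algebra is trivial, so it detects nothing. We use instead the coordinates of an element of $\Spin(q)(F)$ in the standard basis of the Clifford algebra. One coordinate dominates the others, and its index is a word (\S\ref{sdom}). Such leading term arguments go back to Springer \cite{springer}; see \cite{tw} for the general theory.

The main point is to control this word along a rational curve (\S\ref{scurve}). We join two rational points of the line by the usual path of Gauss valuations. The word changes at finitely many places. At each of them the value group is a cyclic extension of $\Gamma$, and this forces the change to lie in $C_4(S)$. Theorem \ref{tmain} is proved in \S\ref{smain}, and the applications are given in \S\S\ref{sex} and \ref{sbch}.
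\end{para}

\section{Spinor groups and $R$-equivalence}

\begin{para}
All fields have characteristic $\ne 2$. We refer to \cite{lam} for quadratic forms and to \cite{kmrt} for spinor groups. We write $\pf{u_1,\dots,u_m}$ for the Pfister form $\bigotimes_i\langle 1,-u_i\rangle$. The pure part $\pi'$ of a Pfister form $\pi$ is defined by $\pi=\langle 1\rangle\perp\pi'$.

Let $(V,q)$ be a nondegenerate quadratic space over $F$, and let $\Cl(q)$ be its Clifford algebra, in which $x^2=q(x)$ for $x\in V$. Let $\GSpin(q)$ be the even Clifford group. By the Cartan--Dieudonn\'e theorem, its points over an extension $E/F$ are the products
\begin{equation}\label{eqprod}
g=\lambda x_1\cdots x_{2m},\qquad \lambda\in E^*,\quad x_j\in V_E,\quad q(x_j)\ne 0.
\end{equation}
The group $\Spin(q)$ is the kernel of the character $N:\GSpin(q)\to\G_m$ given by $N(g)=\lambda^2\prod_jq(x_j)$.
\end{para}

\begin{para}\label{sR}
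Let $G$ be a smooth connected linear group over an infinite field $F$. An element of $G(F)$ is \emph{$R$-trivial} if it has the form $\gamma(0)^{-1}\gamma(1)$, where $\gamma\in G(F(T))$ is regular at $0$ and $1$. These elements form a normal subgroup, which is stable under all $F$-automorphisms of $G$. The quotient is $G(F)/R$ (cf.\ \cite{cts}).

If $G$ is retract rational, then $G(F)/R=1$. Indeed, all the $F$-points of some dense open subset $U$ are then $R$-equivalent, and they are Zariski dense, so that $G(F)=U(F)U(F)^{-1}$. Retract rationality is preserved by field extensions.
\end{para}

\begin{para}\label{slow}
If $\dim q=3$, then $\Spin(q)=\SL_1(H)$ for a quaternion algebra $H$. This is a smooth affine quadric with a rational point, hence it is rational. If $\dim q=4$, then $\Spin(q)$ is the Weil restriction of such a group from an \'etale quadratic algebra, hence it is again rational.
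\end{para}

The next lemma is known (see \cite{me3}). We include its short proof.

\begin{lemma}\label{lpf}
If $\dim q\ge 3$ and $q$ is isotropic or a Pfister neighbour, then $\Spin(q)$ is stably rational.
\end{lemma}

\begin{proof}
The variety $\GSpin(q)$ is a $\G_m$-torsor over $\SO(q)$, which is rational by the Cayley transform. So $\GSpin(q)$ is rational. If $q$ is isotropic, it is universal over every extension of $F$. The $\Spin(q)$-torsor $N$ is then generically trivial, and the claim follows.

Let now $q$ be a neighbour of a Pfister form $\pi$, and let $E/F$ be an extension. We claim that $N(\GSpin(q)(E))$ is the group $D$ of nonzero values of $\pi_E$. It is contained in $D$ by \eqref{eqprod}. Conversely, let $c\in D$. Then $\pi_E\perp -c\pi_E$ is hyperbolic, and $q_E\perp -cq_E$ is similar to a subform of more than half its dimension. So $q_E\perp -cq_E$ is isotropic. Hence $c$ is a ratio of two nonzero values of $q_E$, which proves the claim.

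Let $Y$ be the open subset $\pi\ne 0$ of the space of $\pi$, and let $P$ be the fibre product of $N$ and $\pi:Y\to\G_m$. By the claim, $P\to Y$ is a generically trivial $\Spin(q)$-torsor. Also by the claim, the generic fibre of $P\to\GSpin(q)$ is a smooth affine quadric with a rational point. Thus $\Spin(q)\times Y$ is birational to $P$, and $P$ is rational.
\end{proof}

\section{The dominant word}\label{sdom}

\begin{para}
From here to the end of \S\ref{smain}, $(F,v)$ is a valued field and $(V,q)$ is a monomial form \eqref{eqmon} with $|S|\ge 3$. In particular $\Gamma\ne 0$ and $F$ is infinite. Let $(e_s)_{s\in S}$ be an orthogonal basis with $q(e_s)=a_s$. Fix an order on $S$. For $J\subset S$, let $e_J\in\Cl(q)$ be the ordered product of the $e_s$ with $s\in J$. The $e_J$ form a basis of $\Cl(q)$, and
\begin{equation}\label{eqmult}
e_Je_K=\pm a_{J\cap K}\,e_{J+K},
\end{equation}
where $J+K$ is the symmetric difference.
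\end{para}

\begin{definition}
For $g=\sum_J g_Je_J\in\Cl(q)$, put
\[\nu(g)=\min_J\,\bigl(2v(g_J)+v(a_J)\bigr)\in\Gamma\cup\{\infty\}.\]
A nonzero element $g$ is \emph{dominated by $J$} if this minimum is attained at $J$ and nowhere else. We then write $\Delta(g)=J$.
\end{definition}

\begin{lemma}\label{ldom}
a) Every nonzero $x\in V$ is dominated by a singleton $\{\sigma(x)\}$. We have $v(q(x))=\nu(x)$, and the class of this element in $\Gamma/2\Gamma$ is $\sigma(x)$. In particular, $q$ is anisotropic.\\
b) If $g$ and $h$ are dominated by $J$ and $K$, then $gh$ is dominated by $J+K$.\\
c) The map $\Delta$ is defined on $\Spin(q)(F)$ and is a homomorphism from this group to $C(S)$. For any expression \eqref{eqprod} of $g$, we have
\begin{equation}\label{eqDelta}
\Delta(g)=\{\sigma(x_1)\}+\dots+\{\sigma(x_{2m})\}.
\end{equation}
\end{lemma}

\begin{proof}
a) Write $x=\sum_s c_se_s$. The elements $v(a_sc_s^2)$ with $c_s\ne 0$ are distinct modulo $2\Gamma$. So exactly one of them is minimal, and it is the valuation of $q(x)=\sum_s a_sc_s^2$.

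b) We have $2v(a_{J\cap K})+v(a_{J+K})=v(a_J)+v(a_K)$. By \eqref{eqmult}, $\nu$ is therefore additive on products of scalar multiples of basis elements. It follows that $\nu(g'h')\ge\nu(g')+\nu(h')$ for all $g',h'$. Write $g=g_Je_J+g'$ and $h=h_Ke_K+h'$, with $\nu(g')>\nu(g)$ and $\nu(h')>\nu(h)$. Then
\[\nu(gh-g_Jh_Ke_Je_K)>\nu(g)+\nu(h)=\nu(g_Jh_Ke_Je_K),\]
as required.

c) Nonzero scalars are dominated by the empty set. So a) and b) give \eqref{eqDelta} and the additivity of $\Delta$. The set $\Delta(g)$ has even cardinality. The sum of its elements is the class of $v(\prod_jq(x_j))=-2v(\lambda)$, which is $0$ in $\Gamma/2\Gamma$.
\end{proof}

\begin{para}\label{sext}
Let $(E,w)$ be a valued extension of $(F,v)$, with value group $\Gamma_w$. Suppose that $\Gamma/2\Gamma\to\Gamma_w/2\Gamma_w$ is injective. Then $q_E$ is monomial with support $S$, and the words are the same for $v$ and $w$. Lemma \ref{ldom} gives maps
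\[\sigma_w:V_E-\{0\}\to S,\qquad \Delta_w:\Spin(q)(E)\to C(S),\]
which are related by \eqref{eqDelta}.
\end{para}

\section{Variation along a rational curve}\label{scurve}

The aim of this section is the following result.

\begin{proposition}\label{pinv}
Let $\gamma\in\Spin(q)(F(T))$ be regular at $0$ and $1$. Then
\[\Delta(\gamma(0))\equiv\Delta(\gamma(1))\pmod{C_4(S)}.\]
\end{proposition}

\begin{para}\label{sprim}
Write $\gamma=\lambda x_1\cdots x_{2m}$ as in \eqref{eqprod}. After changing $\lambda$, we may assume that each $x_j$ lies in $V[T]$ and has coprime coordinates. Then $x_j(0)\ne 0$, and $q(x_j(0))\ne 0$ because $q$ is anisotropic. The equation $\lambda^2\prod_jq(x_j)=1$ shows that $\lambda$ is a unit at $0$. Hence
\begin{equation}\label{eqat0}
\Delta(\gamma(0))=\sum_j\{\sigma(x_j(0))\}.
\end{equation}
\end{para}

\begin{para}\label{sgauss}
Put $\Gamma_\Q=\Gamma\otimes\Q$, and order $\Gamma_\Q\times\Z$ lexicographically. For $\rho\in\Gamma_\Q$ and $\epsilon=\pm1$, the formula
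\[w_{\rho,\epsilon}\Bigl(\sum_i c_iT^i\Bigr)=\min_{c_i\ne 0}\,\bigl(v(c_i)+i\rho,\ \epsilon i\bigr)\]
defines a valuation on $F(T)$. It is the Gauss extension of $v$ which gives $T$ the value $(\rho,\epsilon)$. Its value group is the direct sum $\Gamma\oplus\Z(\rho,\epsilon)$, so \S\ref{sext} applies. We denote the resulting maps by $\sigma_\rho^\pm$ and $\Delta_\rho^\pm$.

Let $x=\sum_{s,i}c_{s,i}T^ie_s$ be a nonzero element of $V[T]$. For each pair $(s,i)$ with $c_{s,i}\ne 0$, consider the affine function
\begin{equation}\label{eqaff}
\ell_{s,i}(\rho)=v(a_s)+2v(c_{s,i})+2i\rho
\end{equation}
on $\Gamma_\Q$. Two of these functions with the same slope have different constant terms. So any two of them agree at one point at most. Among the pairs $(s,i)$ for which $\ell_{s,i}(\rho)$ is minimal, the one with the least $i$ has $s=\sigma^+_\rho(x)$, and the one with the greatest $i$ has $s=\sigma^-_\rho(x)$.
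\end{para}

\begin{lemma}\label{ljump}
For every $\rho\in\Gamma_\Q$, we have $\Delta^+_\rho(\gamma)+\Delta^-_\rho(\gamma)\in C_4(S)$.
\end{lemma}

\begin{proof}
Put $\Gamma_\rho=\Gamma+\Z\rho\subset\Gamma_\Q$ and $K=(\Gamma\cap2\Gamma_\rho)/2\Gamma$. Division by $2$ identifies $K$ with the subgroup killed by $2$ in the finite cyclic group $\Gamma_\rho/\Gamma$. So $K$ has at most two elements.

Put $s_j^\pm=\sigma^\pm_\rho(x_j)$. By \eqref{eqaff}, we have $s_j^++s_j^-\in K$. If $K=0$, the lemma follows at once. Otherwise let $\kappa$ be the nonzero element of $K$, and let $M$ be the set of $j$ such that $s_j^+\ne s_j^-$. Then
\[\Delta^+_\rho(\gamma)+\Delta^-_\rho(\gamma)=\sum_{j\in M}\{s_j^+,\,s_j^++\kappa\}.\]
The left hand side is a word by \S\ref{sext}. Adding up its elements gives $|M|\kappa=0$, so $|M|$ is even. Each term on the right is a coset of $K$ contained in $S$. The sum of two such cosets is either empty or a word of cardinality $4$. We conclude by grouping the terms in pairs.
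\end{proof}

\begin{proof}[Proof of Proposition \ref{pinv}]
Choose $0=\rho_0<\rho_1<\dots<\rho_N$ in $\Gamma_\Q$ so that the list contains every $\rho>0$ at which two of the functions \eqref{eqaff} attached to the same $x_j$ agree.

Fix $j$, and let $h<N$. On the interval $(\rho_h,\rho_{h+1})$, one of the functions attached to $x_j$ is strictly smaller than all the others. It is minimal at $\rho_h$, and has the least slope among those which are minimal there. It is also minimal at $\rho_{h+1}$, and has the greatest slope among those which are minimal there. By \S\ref{sgauss},
\[\sigma^+_{\rho_h}(x_j)=\sigma^-_{\rho_{h+1}}(x_j).\]
On $(\rho_N,\infty)$, the smallest function is the one with the least constant term among those of least slope. This slope is $0$, since $x_j(0)\ne 0$. Therefore $\sigma^+_{\rho_N}(x_j)=\sigma(x_j(0))$.

Summing over $j$ and using \eqref{eqat0}, we obtain
\[\Delta^+_{\rho_h}(\gamma)=\Delta^-_{\rho_{h+1}}(\gamma)\quad(h<N),\qquad \Delta^+_{\rho_N}(\gamma)=\Delta(\gamma(0)).\]
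By Lemma \ref{ljump}, it follows that $\Delta(\gamma(0))\equiv\Delta^+_0(\gamma)$ modulo $C_4(S)$.

Let $u$ be the valuation on $F(T)$ defined by $u(\sum c_iT^i)=\min v(c_i)$. Its value group is $\Gamma$, so \S\ref{sext} applies to it. All the pairs $(s,i)$ which minimize $\ell_{s,i}(0)$ for $x_j$ have $s=\sigma_u(x_j)$. Thus $\Delta^+_0(\gamma)=\Delta_u(\gamma)$, and
\begin{equation}\label{eqgauss}
\Delta(\gamma(0))\equiv\Delta_u(\gamma)\pmod{C_4(S)}.
\end{equation}
The substitution $T\mapsto 1-T$ preserves $u$, hence also $\Delta_u$. Applying \eqref{eqgauss} to $\gamma(1-T)$, we find $\Delta(\gamma(1))\equiv\Delta_u(\gamma)$.
\end{proof}

\section{Main theorem}\label{smain}

\begin{proof}[Proof of Theorem \ref{tmain} a)]
By Lemma \ref{ldom} c) and Proposition \ref{pinv}, $\Delta$ induces a homomorphism \eqref{eqdelta}. Let $J$ be a word with $a_J=b^2$, where $b\in F^*$. Then $b^{-1}e_J$ lies in $\Spin(q)(F)$, and $\Delta(b^{-1}e_J)=J$.
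\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain} b)]
By Hensel's lemma, every unit of $v$ is a square. So $v$ induces an isomorphism $F^*/F^{*2}\iso\Gamma/2\Gamma$. As $-1$ is a square, the diagonal entries of an anisotropic form have distinct square classes. This gives the first assertion.

Let $R\subset\Spin(q)(F)$ be the subgroup of $R$-trivial elements. Every subspace $W\subset V$ is nondegenerate, because $q$ is anisotropic. By \S\S\ref{sR} and \ref{slow},
\begin{equation}\label{eqsmall}
\Spin(q|_W)(F)\subset R\qquad\text{if }\dim W=3\text{ or }4.
\end{equation}
In particular, $-1\in R$.

For a word $J$, the element $a_J$ is a square $b^2$. Let $\eta(J)$ be the class of $b^{-1}e_J$ modulo $R$; it does not depend on the sign of $b$. By \eqref{eqmult}, $\eta$ is a homomorphism on $C(S)$. By \eqref{eqsmall}, it kills $C_4(S)$. We get a homomorphism
\[\eta:\Phi(S)\to\Spin(q)(F)/R\]
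such that $\delta\circ\eta$ is the identity. It remains to see that $\eta$ is surjective.

Let $\Lambda\subset\Cl(q)^*$ be the group generated by $F^*$ and the nonzero vectors. It acts by conjugation on the algebraic group $\Spin(q)$, so $R$ is normal in $\Lambda$. Let $x\in V$ be nonzero and put $s=\sigma(x)$. By Lemma \ref{ldom} a), $q(x)=c^2a_s$ for some $c\in F^*$. The element
\[x(ce_s)^{-1}=(ca_s)^{-1}xe_s\]
lies in the spinor group of a $3$-dimensional subspace containing $x$ and $e_s$. So it belongs to $R$, and $x\equiv ce_s$ in $\Lambda/R$.

By \eqref{eqprod} and \eqref{eqmult}, every $g\in\Spin(q)(F)$ is therefore congruent modulo $R$ to $\mu e_J$, with $J=\Delta(g)$ and $\mu\in F^*$. This element lies in $\Spin(q)(F)$, so $\mu^2a_J=1$. Hence the class of $g$ is $\eta(J)$.
\end{proof}

\section{Forms in $I^n$}\label{sex}

\begin{para}\label{sfunct}
Call a word \emph{essential} if its class in $\Phi(S)$ is nonzero. Let $\phi$ be a linear map of $\F_2$-vector spaces which sends a finite set $S'$ into $S$. The linear map on subsets defined by $\{s\}\mapsto\{\phi(s)\}$ sends words to words. If two elements of a word of cardinality $4$ have the same image, so do the other two. So such a word goes to $0$ or to a word of cardinality $4$. Thus $\phi$ induces a homomorphism $\Phi(S')\to\Phi(S)$. In particular, a word of $S'$ is essential if its image is.
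\end{para}

\begin{para}\label{ssigned}
Let $F=k(t_1,\dots,t_r)$. Give it the valuation induced from $k((t_1))\dots((t_r))$, with value group $\Z^r$. For $s\in\F_2^r$, let $t^s$ be the corresponding squarefree monomial. A \emph{signed form with support} $S\subset\F_2^r$ is a form $\langle\pm t^s\rangle_{s\in S}$, with any choice of signs.

Suppose that $q$ is a signed form and that its support has an essential word $J$. Then $a_J$ is a square in $F'=k(\sqrt{-1})(t_1,\dots,t_r)$. Theorem \ref{tmain} a) gives $\Spin(q)(F')/R\ne 1$. By \S\ref{sR}, $\Spin(q)$ is not retract rational over $F$.

We say that $d$ is \emph{$n$-admissible} if, for some $r$, there is a signed form of dimension $d$ in $I^nF$ whose support has an essential word of cardinality $6$.
\end{para}

\begin{lemma}\label{lbase}
For $2\le\mu\le n$, the integer $2^{n+1}-2^{n-\mu+1}$ is $n$-admissible, with $r=n+\mu$.
\end{lemma}

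\begin{proof}
Split the variables into three sets of sizes $n-\mu$, $\mu$, $\mu$. Let $\pi_0,\pi_1,\pi_2$ be the Pfister forms on these sets, and let $\F_2^r=W_0\oplus W_1\oplus W_2$ be the corresponding decomposition. Put
\[q=\pi_0\otimes(\pi_1'\perp-\pi_2').\]
Its Witt class is $\pi_0(\pi_1-\pi_2)\in I^nF$. It is a signed form of the required dimension. Its support is $W_0\times S_\mu$, where
\[S_\mu=(W_1\cup W_2)-\{0\}\subset W_1\oplus W_2.\]
By \S\ref{sfunct}, applied to the projection onto $W_1\oplus W_2$, it is enough to find an essential word of cardinality $6$ in $S_\mu$.

Let $K$ be a word of $S_\mu$. For $i=1,2$, the elements of $K\cap W_i$ add up to $0$, so $|K\cap W_i|\ne 1$. If $|K|=4$, it follows that $|K\cap W_1|$ is even. Thus $K\mapsto|K\cap W_1|\bmod 2$ is a linear form on $\Phi(S_\mu)$. Choose independent vectors $y_i,z_i\in W_i$. The linear form takes the value $1$ on the word
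\[\{y_1,\ z_1,\ y_1+z_1,\ y_2,\ z_2,\ y_2+z_2\},\]
which is therefore essential.
\end{proof}

\begin{lemma}\label{lstep}
If $d\ge 8$ is $n$-admissible, so are $d+2^n-2$ and $d+2^n-4$.
\end{lemma}

\begin{proof}
Let $q\in I^nF$ be a signed form of dimension $d$, with support $S$ and essential word $J$ of cardinality $6$. Let $j\in\{0,1\}$, and choose $B\subset S-J$ of cardinality $2^j$. Write $q=\beta\perp q_1$, where $\beta$ is the part supported on $B$. Note that $\beta\in I^jF$.

Adjoin new variables $u_1,\dots,u_{n-j}$, and put
\[\pi=\pf{u_1,\dots,u_{n-j}},\qquad \tilde q=q_1\perp-(\beta\otimes\pi').\]
The Witt class of $\tilde q$ is $q-\beta\pi$, which lies in $I^n$. The form $\tilde q$ is signed, with support
\[\bigl((S-B)\times\{0\}\bigr)\ \cup\ \bigl(B\times(\F_2^{n-j}-\{0\})\bigr),\]
and has dimension $d+2^n-2^{j+1}$. The first projection sends this support into $S$, and sends the word $J\times\{0\}$ to $J$. So $J\times\{0\}$ is essential by \S\ref{sfunct}.
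\end{proof}

\begin{proof}[Proof of Theorem \ref{tIn}]
a) By \S\ref{ssigned}, we only have to check that $d$ is $n$-admissible. For $d=2^{n+1}-2^i$, apply Lemma \ref{lbase} with $\mu=n+1-i$. The case $\mu=2$ gives $d=3\cdot2^{n-1}\ge 12$ and $r=n+2$. The positive integers $2^n-2$ and $2^n-4$ have greatest common divisor $2$. So Lemma \ref{lstep} yields all sufficiently large even $d$.

b) By Lemma \ref{lpf}, we may assume that $q$ is anisotropic. By \cite{karpenko}, the dimension of an anisotropic form in $I^nF$, if less than $2^{n+1}$, equals $2^{n+1}-2^i$ for some $i$ with $1\le i\le n+1$. Hence $\dim q=2^n$. By \cite{ap}, $q$ is then similar to a Pfister form, and Lemma \ref{lpf} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tinner}]
The integers $12$ and $14$ are $3$-admissible by Lemma \ref{lbase}. By Lemma \ref{lstep}, so is every even $d\ge 12$. Let $d\ge 11$ be odd. Take a signed form in $I^3F$ of dimension $d+1$, with an essential word $J$ of cardinality $6$, and delete one entry outside $J$. The resulting form is strongly inner, and $J$ remains essential by \S\ref{sfunct}. So \S\ref{ssigned} settles all $d\ge 11$.

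Let $q$ be strongly inner of dimension $d\le 10$. By Lemma \ref{lpf}, it suffices to show that $q$ is a Pfister neighbour if it is anisotropic. A nonzero anisotropic form in $I^3F$ of dimension $\le 10$ is similar to a $3$-fold Pfister form, as we saw in the preceding proof (this case is due to Pfister \cite{pfister}). This settles even $d$.

If $d$ is odd, choose $c$ with $q\perp\langle c\rangle\in I^3F$. The anisotropic part of this form has dimension $d-1$ or $d+1$. So it is nonzero, and it is isometric to $a\pi$ for some $a\in F^*$ and some $3$-fold Pfister form $\pi$. Either $d=7$ and $q\subset a\pi$, or $d=9$ and $q\simeq a\pi\perp\langle-c\rangle$. In the first case $q$ is a neighbour of $\pi$. In the second it is a neighbour of $\pi\otimes\pf{ac}$.
\end{proof}

\section{Forms without short words}\label{sbch}

\begin{para}
In this section $k$ is algebraically closed and $F=k((t_1))\dots((t_r))$, so that Theorem \ref{tmain} b) applies. For $S\subset\F_2^r$, put $q_S=\langle t^s\rangle_{s\in S}$. We use two standard constructions of coding theory, the Reed--Muller codes and the extended BCH codes \cite{ms}, and prove the few facts that we need about them.
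\end{para}

\begin{lemma}\label{lrm}
Suppose that $\sum_{s\in S}P(s)=0$ for every polynomial function $P:\F_2^r\to\F_2$ of degree $<n$. Then $q_S\in I^nF$.
\end{lemma}

\begin{proof}
We have $2=0$ in the Witt ring of $F$. Hence $\langle t^s\rangle=\prod_i(1+s_i\pf{t_i})$ in this ring, and
\[q_S=\sum_{L\subset\{1,\dots,r\}}\Bigl(\sum_{s\in S}\prod_{i\in L}s_i\Bigr)\prod_{i\in L}\pf{t_i}.\]
The coefficients with $|L|<n$ vanish by hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cbch}]
Take $r=em$, choose an $\F_2$-basis of $\F_{2^m}$, and put
\[S=\{(z,z^3,\dots,z^{2e-1})\mid z\in\F_{2^m}\}\subset(\F_{2^m})^e=\F_2^r.\]
Let $q=q_S$; its dimension is $2^m$. The coordinates of a point of $S$ are polynomials of degree $\le 2e$ in the $m$ coordinates of $z$. So a polynomial of degree $<n$ on $\F_2^r$ pulls back to a polynomial of degree $\le 2e(n-1)<m$ on $\F_2^m$. The values of such a polynomial add up to $0$. By Lemma \ref{lrm}, $q\in I^nF$.

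A word of $S$ corresponds to a subset $Z\subset\F_{2^m}$ such that $\sum_{z\in Z}z^i=0$ for $i=0$ and for all odd $i<2e$ (with $0^0=1$). By squaring, this holds for all $i$ with $0\le i\le 2e$. The nonvanishing of Vandermonde determinants then shows that
\begin{equation}\label{eqlong}
\text{every nonempty word has cardinality at least }2e+2.
\end{equation}
Since $e\ge 2$, we get $C_4(S)=0$. By Theorem \ref{tmain} b), $\Delta$ induces an isomorphism $\Spin(q)(F)/R\iso C(S)$. The space $C(S)$ is defined by $em+1$ linear equations in a space of dimension $2^m$. We have $m\ge 5$ and $e<m/2$, so $em+1<2^m$. This proves a).

Let $W\subset V$ have dimension $\le 2e+1$. Nonzero vectors with distinct values of $\sigma$ are linearly independent, since their nonzero multiples have distinct values of $\nu$. So $\sigma$ takes at most $2e+1$ values on $W-\{0\}$. If $g\in\Spin(q|_W)(F)$, then $\Delta(g)$ is contained in this set of values, by \eqref{eqDelta}. By \eqref{eqlong}, $\Delta(g)$ is empty. So $g$ is $R$-trivial in $\Spin(q)(F)$, which proves b).
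\end{proof}

\end{document}
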